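\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cB{{\mathcal B}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\newcommand\db{{\bar\partial}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Jac}{Jac}

\title[Systolically extremal metrics]{Systolically extremal metrics are continuous but never smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

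\begin{abstract}
We prove that, in every genus $g\geq2$, the optimal systolic inequality
is realized by a continuous metric which has finitely many zeros and is
real analytic on a dense open set, and that no smooth Riemannian metric
realizes it. The same holds in every conformal class. The proof turns
the directions of the systolic loops into a rational first integral of
the geodesic flow, whose critical values solve an elliptic system. We
also show that Calabi's genus three surface is not extremal.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed orientable surface of genus~$g\geq2$. Given
a metric on~$M$, we write $\sys(M)$ for the infimum of the lengths of
the noncontractible loops, and
\[
\sigma(M)=\frac{\area(M)}{\sys(M)^2}
\]
for the \emph{systolic area}. Let $\sigma_g$ be the infimum of
$\sigma(M)$ over all smooth Riemannian metrics. A metric, possibly
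singular, is \emph{extremal} if its systolic area is~$\sigma_g$.

On the torus, the extremal metric is flat and hexagonal by Loewner's
theorem. Katz and Sabourau~\cite{KS24} extended Loewner's bound to all
nonpositively curved surfaces, and Li~\cite{Li} deduced
$\sigma_g\geq\frac{\sqrt3}{2}$ from the work of Chodosh and
Vikman~\cite{CV}. These bounds do not tell us what an extremal surface
of higher genus looks like. In 1983, Gromov~\cite[pp.~62--65]{Gr83}
proposed a construction of extremal metrics as weak limits, with a
conformal factor in~$L^2$. Calabi~\cite{Ca} and Bryant~\cite{Br} studied
their differential equations, assuming regularity. The regularity
problem was solved in~\cite{KS21} for the minimizers among nonpositively
curved metrics, and is recorded there as open for unrestricted metrics.
Within a fixed conformal class, it is Zwiebach's minimal area
problem~\cite{Zw}. Its solution comes from a quadratic differential when
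the systolic loops do not cross; for the crossing case, see the
conditional results of~\cite{WZ} and the numerical work~\cite{HZ}.

Our main result needs no curvature or regularity assumption.

\begin{theorem}\label{theo:main}
In every genus $g\geq2$, there is an extremal metric $\rho^2h$, where
$h$ is hyperbolic and the function $\rho:M\to[0,\infty)$ is continuous,
has finitely many zeros, and is real analytic on a dense open set. No
smooth Riemannian metric is extremal.
\end{theorem}

It follows from a statement valid in each conformal class. For a
hyperbolic metric~$h$, let $\sigma(h)$ be the infimum of the systolic
area over the smooth metrics conformal to~$h$.

\begin{theorem}\label{theo:conf}
For every hyperbolic metric~$h$ on~$M$, there is a unique continuous
function $\rho\geq0$ such that $\rho^2h$ has unit systole and
area~$\sigma(h)$. The conformal factors of every minimizing sequence of
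unit systole converge to~$\rho$ in~$L^2$. Moreover,
\begin{enumerate}
\item $\rho$ has at most $4(g-1)(2g+1)$ zeros;
\item $\rho$ is real analytic on a dense open set;
\item $\rho$ is not a positive function of class~$C^2$.
\end{enumerate}
\end{theorem}

In genus three, Calabi~\cite{Ca} put forward a piecewise flat surface of
systolic area $\frac{7\sqrt3}{8}\approx1.515$ as a candidate for the
extremal surface. It is critical for certain variations by~\cite{Sab},
and \cite[\S4]{KS24} asks whether it can be beaten. We show that it can,
even in nonpositive curvature.

\begin{theorem}\label{theo:three}
There is a nonpositively curved piecewise flat surface of genus three
with systolic area $18\sqrt2-24\approx1.456$.
\end{theorem}

Let us outline the proof of Theorem~\ref{theo:conf}. By convex duality,
$\rho$ is the density of a measure on systolic loops. At almost every
point, these loops have at most $2g+1$ directions. We encode the
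directions and their weights in a rational function~$f$ of the velocity,
which turns out to be a first integral of the geodesic flow. Its
critical values therefore solve Beltrami equations, and cannot move far
with little energy. The difficulty is that the number of directions
varies, and ellipticity is lost when a weight vanishes or two directions
merge. However, the critical values that survive such a degeneration
still solve an elliptic system by themselves. Applying this at a limit
configuration with the largest number of directions gives continuity.
Finally, if the metric were smooth, averaging over the Liouville measure
would show that the first integral forces quadratic area growth in the
universal cover.

Several ingredients come from elsewhere. Measures on systolic loops
appear in Bavard's extremality criterion~\cite{Bav}. The duality of
Section~\ref{sec:loops} is that of~\cite{CJS,ADS}, and
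Lemma~\ref{lem:H1} follows the method of regularity via
duality~\cite{San}. The moment equations are a weak form of those of
Guillemin and Kazhdan~\cite{GK}, and fiberwise holomorphic first
integrals are used in~\cite{PU}. For smooth polynomial first integrals,
the holomorphic leading coefficient appears in~\cite{Ko}, and critical
values serve as Riemann invariants in~\cite{BM}. For growth as an
obstruction to integrability, see~\cite{Pa}.

\section{Loops and measures}\label{sec:loops}

In this section, we construct~$\rho$ as the density of a measure on
loops, and bound the number of directions of these loops at a point.

Fix a hyperbolic metric~$h$, with length and area elements $ds$
and~$dA$, and write $\|\cdot\|$ for the $L^2$-norm. A Borel function
$u\geq0$ is \emph{admissible} if $\int_\gamma u\,ds\geq1$ for every
noncontractible Lipschitz loop~$\gamma$. Thus, $\sigma(h)$ is the
infimum of~$\|u\|^2$ over the smooth positive admissible functions.

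\begin{definition}
Let $\Gamma$ be the space of continuous noncontractible loops, with the
uniform topology. A \emph{plan} is a finite Borel measure~$\mu$
on~$\Gamma$, carried by Lipschitz loops, which has a \emph{density}
$\nu_\mu\in L^2(M)$ in the sense that
\begin{equation}\label{eq:density}
\int_\Gamma\int_\gamma\phi\,ds\,d\mu(\gamma)=\int_M\phi\,\nu_\mu\,dA
\end{equation}
for every Borel function $\phi\geq0$. Its mass is denoted by~$|\mu|$.
\end{definition}

\begin{lemma}
Some plan~$\mu$ maximizes $2|\mu|-\|\nu_\mu\|^2$. Its density
$\rho=\nu_\mu$ satisfies
\begin{equation}\label{eq:dual}
\|\rho\|^2=|\mu|
\quad\text{and}\quad
\int_M\rho\,\nu_{\mu'}\,dA\geq|\mu'|\ \text{ for every plan }\mu'.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sys(h)\,|\mu|\leq\int\nu_\mu\,dA\leq C\|\nu_\mu\|$. Along a
maximizing sequence~$\mu_j$, the masses, the norms $\|\nu_{\mu_j}\|$ and
the integrals of the length are therefore bounded. Parametrize the loops
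at constant speed. By Markov's inequality and the Arzel\`a--Ascoli
theorem, the sequence is tight. We may thus assume that $\mu_j\to\mu$
weakly and $\nu_{\mu_j}\to\nu$ weakly in~$L^2$. The Lipschitz constant
of~$\gamma$ is lower semicontinuous, and so is $\int_\gamma\phi\,ds$ for
continuous $\phi\geq0$. Hence $\mu$ is a plan with $\nu_\mu\leq\nu$, and
it is a maximizer. Comparing it with $t\mu$ and with $\mu+t\mu'$
gives~\eqref{eq:dual}.
\end{proof}

From now on, we fix $\mu$ and a Borel representative of~$\rho$.

\begin{lemma}\label{lem:smooth}
There are smooth positive admissible functions $\rho_\varepsilon$
converging to~$\rho$ in~$L^2$. The convergence holds in~$H^1$ if
$\rho\in H^1$, and is uniform if $\rho$ is continuous. Every admissible
$u\in L^2$ satisfies
\begin{equation}\label{eq:unique}
\|u-\rho\|^2\leq\|u\|^2-\|\rho\|^2.
\end{equation}
In particular, $\sigma(h)=\|\rho\|^2$.
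\end{lemma}

\begin{proof}
Choose smooth vector fields $V_1,\dots,V_l$ spanning every tangent
plane, and let $\Phi_t$ be the time-one flow of $\sum t_iV_i$. Let
$\eta_\varepsilon$ be a smooth probability density supported in
$\{|t|<\varepsilon\}$. For small~$\varepsilon$, the map
$t\mapsto\Phi_t(x)$ is a submersion there, so the operator
$\rho\mapsto\bar\rho_\varepsilon=\int\rho\circ\Phi_t\,\eta_\varepsilon(t)\,dt$
has a smooth kernel. For the same reason, if $\gamma$ is a
noncontractible Lipschitz loop, the law of $\Phi_t\circ\gamma$ is a plan
of mass one. By~\eqref{eq:dual},
\[
1\leq(1+C\varepsilon)\int_\gamma\bar\rho_\varepsilon\,ds,
\]
with $C$ independent of~$\gamma$. Take
$\rho_\varepsilon=(1+C\varepsilon)\bar\rho_\varepsilon+\varepsilon$. The
convergence statements follow from the continuity of
$t\mapsto\rho\circ\Phi_t$ in the relevant spaces. Finally, an admissible
$u$ satisfies $\int u\rho\,dA\geq|\mu|=\|\rho\|^2$, which
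is~\eqref{eq:unique}.
\end{proof}

The measure $ds\,d\mu(\gamma)$ on the pairs $(\gamma,s)$ projects to
$\rho\,dA$ under $(\gamma,s)\mapsto\gamma(s)$. Disintegrate it, and let
$\tau_x$ be the conditional law of the tangent line of~$\gamma$ given
$\gamma(s)=x$. We write $T$ for the unit tangent vector.

\begin{lemma}\label{lem:H1}
We have $\rho\in H^1(M)$. In particular, $\rho\in L^p(M)$ for all
$p<\infty$.
\end{lemma}

\begin{proof}
Let $\Psi_t$ be the flow of a smooth vector field~$V$. The image
of~$\mu$ under~$\Psi_t$ is a plan of the same mass, whose
density~$\nu_t$ is given by
\[
\nu_t\circ\Psi_t=\rho\,b_t,\qquad
b_t(x)=\frac{1}{\Jac\Psi_t(x)}\int|D\Psi_t(T)|\,d\tau_x.
\]
Here $b_0=1$, and the $t$-derivatives of~$b_t$ are bounded uniformly
in~$x$. Thus $\|\nu_t\|^2=\int\rho^2b_t^2\Jac\Psi_t\,dA$ is smooth
in~$t$, and it is minimal at $t=0$. With~\eqref{eq:dual}, this gives
\[
\|\nu_t-\rho\|^2\leq\|\nu_t\|^2-\|\rho\|^2=O(t^2).
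\]
Hence $\|\rho\circ\Psi_t-\rho\|=O(t)$, that is, $V\rho\in L^2$.
\end{proof}

In a conformal coordinate~$z$, we keep the letter~$\rho$ for the factor
of the metric with respect to~$|dz|$, and we take $ds$, $dA$ and~$T$ to
be Euclidean. Formula~\eqref{eq:density} is unchanged by this
convention. Fix a subsequence~$\rho_j$ of the~$\rho_\varepsilon$ with
$\sum\|\rho_j-\rho\|_{H^1}<\infty$.

\begin{lemma}\label{lem:good}
Almost every loop~$\gamma$, parametrized by arclength, is simple and
satisfies $\int_\gamma|\rho_j-\rho|\,ds\to0$ and
$\int_\gamma\rho\,ds=1$. In every conformal chart, $\rho T$ agrees
almost everywhere on~$\gamma$ with an absolutely continuous function,
and
\begin{equation}\label{eq:geod}
\frac{d}{ds}(\rho T)=\nabla\rho.
\end{equation}
\end{lemma}

We call these loops \emph{good}.

\begin{proof}
By~\eqref{eq:density}, for almost every~$\gamma$, both $\rho_j-\rho$ and
$\nabla\rho_j-\nabla\rho$ tend to zero in $L^1(\gamma)$, and $\rho>0$
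almost everywhere on~$\gamma$. In particular, $\rho$ is essentially
bounded on~$\gamma$, and every noncontractible subloop of~$\gamma$ has
$\rho$-length at least one. Since $\|\rho\|^2=|\mu|$, almost every loop
has $\rho$-length exactly one. It is then simple, for a double point
would give a shorter noncontractible subloop.

Let $E\subseteq\Gamma$ be Borel and $\Psi_t$ be the flow of~$V$.
By~\eqref{eq:dual}, the function
\[
t\longmapsto\int_E\int_\gamma(\rho\circ\Psi_t)\,|D\Psi_t(T)|\,ds\,d\mu
\]
is minimal at $t=0$. It is differentiable there, as
$(\rho\circ\Psi_t-\rho)/t\to V\rho$ in~$L^2$. Let $E$ vary, and let $V$
range over a countable $C^1$-dense set. We find that almost every loop
is stationary for all~$V$. In a chart containing the support of~$V$,
this reads
\[
\int_\gamma\Big(\nabla\rho\cdot V+\rho T\cdot\frac{d}{ds}V(\gamma)\Big)\,ds=0.
\]
By the Schoenflies theorem, each point of~$\gamma$ lies in a simply
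connected open set~$U$ which meets~$\gamma$ in a single arc, dividing
$U$ into two domains. Let $u$ be a component of
$\rho T-\int\nabla\rho\,ds$ on this arc. Integrating by parts, we see
that the vector measure $u\,T\,ds$ is divergence-free in~$U$. It is
therefore the rotated gradient of a function which is constant on each
of the two domains. Such measures form a one-dimensional space, which
contains $T\,ds$. So $u$ is constant, and \eqref{eq:geod} follows.
\end{proof}

\begin{proposition}\label{prop:finite}
For almost every~$x$ with $\rho(x)>0$, the measure~$\tau_x$ is supported
on at most $N=2g+1$ lines.
\end{proposition}

\begin{proof}
We may assume that $x$ is an $L^4$-Lebesgue point of~$\rho$, and that
the conditional measure at~$x$ is carried by pairs $(\gamma,s)$ where
$\gamma$ is good, has a unit tangent vector at~$s$, and $s$ is a
Lebesgue point of $\rho\circ\gamma$. We claim that two such loops
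$\alpha$ and~$\beta$ with distinct tangent lines at~$x$ meet only
at~$x$.

Otherwise, a second common point cuts them into arcs $\alpha_1,\alpha_2$
and $\beta_1,\beta_2$ starting at~$x$. We may assume that the
$\rho$-lengths satisfy $|\alpha_1|\leq|\beta_1|\leq\frac12$. The loops
$\alpha_1\beta_1^{-1}$ and $\alpha_1\beta_2^{-1}$ have $\rho$-length at
most one, and one of them is noncontractible. In a chart at~$x$, remove
from this loop the two arcs of Euclidean length~$r$ adjacent to~$x$.
Their total $\rho$-length is $2r\rho(x)+o(r)$. As the loop has a corner
at~$x$, their other endpoints $P,P'$ are at distance at most
$(2-3\delta)r$, for some fixed $\delta>0$ and all small~$r$.

Close up the loop with a broken segment $PyP'$, where $y$ is uniformly
distributed in the disk of radius~$\delta r$ around the midpoint
of~$PP'$. These paths have Euclidean length at most $(2-\delta)r$. Their
averaged length measure is supported in $B(x,3r)$, with density at most
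$C_\delta(|z-P|^{-1}+|z-P'|^{-1})$. The $L^{4/3}$-norm of this density
is $O(r^{1/2})$, while $\|\rho-\rho(x)\|_{L^4(B(x,3r))}=o(r^{1/2})$.
Since $\rho_j\to\rho$ in~$L^4$, the average $\rho_j$-length of the new
loops converges to a limit at most $1-\delta r\rho(x)+o(r)$. For small
$r$, this contradicts the admissibility of~$\rho_j$, and the claim
follows.

If $\tau_x$ were not supported on $2g+1$ lines, we would obtain $2g+2$
simple loops with pairwise intersection numbers equal to one modulo two.
Their self-intersection numbers vanish because $M$ is orientable. The
resulting Gram matrix has even size, so its square is the identity
modulo two. This is impossible, since $H_1(M;\Z_2)$ has dimension~$2g$.
\end{proof}

\section{Directions and moments}

We now translate the geodesic equation into equations for the moments
of~$\tau_x$. They produce a holomorphic differential, which controls the
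zeros of~$\rho$, and a first integral.

In a conformal chart, we identify the line spanned by~$T$ with the point
$\omega=T^2$ of the unit circle. Let $\cK$ be the set of probability
measures on the circle supported on at most $N$ points, with the weak
topology. It is compact. For $\tau\in\cK$ and $k\geq0$, let
$m_k=\int\bar\omega^k\,d\tau$. We also denote by~$m_k$ the function
obtained by taking $\tau=\tau_x$.

\begin{lemma}
For every $k\geq0$, we have, in the sense of distributions,
\begin{equation}\label{eq:moments}
\db(\rho^{2k+2}m_{k+1})+\partial(\rho^{2k+2}m_k)
=(4k+2)\,\rho^{2k+1}m_k\,\partial\rho.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a test function. By~\eqref{eq:geod}, the derivative of
$\rho\bar T$ along a good loop is $2\partial\rho$. Therefore,
\[
\frac{d}{ds}\big((\rho\bar T)^{2k+1}\phi\big)
=(4k+2)\rho^{2k}\bar\omega^k\phi\,\partial\rho
+\rho^{2k+1}\big(\bar\omega^k\partial\phi+\bar\omega^{k+1}\db\phi\big).
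\]
The left-hand side has zero integral over the loop. Integrate with
respect to~$\mu$; all the terms are integrable by Lemma~\ref{lem:H1}.
\end{proof}

\begin{proposition}\label{prop:q}
For some $1\leq\kappa\leq N$, there is a nonzero holomorphic
differential $q\,dz^{2\kappa}$ on~$M$ with $|q|\leq\rho^{2\kappa}$
almost everywhere.
\end{proposition}

\begin{proof}
Each $\rho^{2k}m_k\,dz^{2k}$ is independent of the chart. If
$\tau\in\cK$ has atoms~$\omega_i$, the polynomial
$\prod(\bar\omega-\bar\omega_i)$ in~$\bar\omega$ has zero integral and a
nonzero constant term. Hence $m_1,\dots,m_N$ do not all vanish. As
$\|\rho\|\neq0$ by~\eqref{eq:dual}, there is a least $\kappa\geq1$ such
that $q=\rho^{2\kappa}m_\kappa$ is not almost everywhere zero on~$M$,
and $\kappa\leq N$. Equation~\eqref{eq:moments} with $k=\kappa-1$ gives
$\db q=0$.
\end{proof}

In particular, $\rho>0$ almost everywhere. The next estimate shows that
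the first $N$ moments control all the others.

\begin{lemma}\label{lem:interp}
For $\tau,\tau'\in\cK$ and $k\geq1$, we have
\[
|m_k-m_k'|\leq C_N\,k^{2N}\max_{1\leq l\leq N}|m_l-m_l'|.
\]
\end{lemma}

\begin{proof}
Interpolate $t^{k+N}$ at the conjugates of the atoms of $\tau$
and~$\tau'$. Its divided differences of order~$l$ at points of the unit
circle are bounded by $\binom{k+N}{l}$. By Newton's formula, the
interpolating polynomial has degree less than~$2N$ and coefficients
$O(k^{2N})$. Divide by~$t^N$, put $t=\bar\omega$, and integrate against
$\tau-\tau'$.
\end{proof}

We do not yet know that $\rho$ is bounded. To work in a compact space,
we retain $\log\rho$ only modulo a period.

\begin{definition}
For $\rho>0$ and $\tau\in\cK$, let $\varphi=2\log\rho$ and
$\chi=\min(\rho,1)$. The corresponding \emph{state} is
\[
\chi\cdot(e^{i\varphi},m_1,\dots,m_N)\in\C^{N+1}.
\]
The states together with the origin form a compact set~$\cS$. In a
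conformal chart, let $S(x)$ be the state of $(\rho(x),\tau_x)$. For
$\tau=\sum\lambda_i\delta_{\omega_i}$, we also set
\[
f(\zeta)=\sum_{k\geq1}m_k\zeta^k=\sum_i\lambda_i\frac{\zeta}{\omega_i-\zeta}.
\]
\end{definition}

A nonzero state determines $\tau$, and $\varphi$ modulo~$2\pi$. Given
these data, the possible values of~$\chi$ form a discrete subset
of~$(0,1]$. By Lemma~\ref{lem:interp}, the restriction of~$f$ to a
compact subset of the open unit disk is a locally Lipschitz function on
$\cS\setminus\{0\}$, for the uniform norm. On the unit circle, away from
the poles,
\begin{equation}\label{eq:circle}
\operatorname{Re}f=-\frac12
\quad\text{and}\quad
\zeta f'=-\sum_i\frac{\lambda_i}{|\omega_i-\zeta|^2}<0.
\end{equation}
Primes denote derivatives in~$\zeta$, whereas $\partial$ and~$\db$ act
on the point of the surface.

\begin{proposition}\label{prop:transport}
We have $S\in H^1_{\rm loc}$ and, at almost every point,
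\begin{equation}\label{eq:transport}
\db f+\zeta\,\partial f+\zeta f'\,(\db\varphi-\zeta\,\partial\varphi)=0
\quad\text{for }|\zeta|<1.
\end{equation}
\end{proposition}

\begin{proof}
The first component of~$S$ is a Lipschitz function of~$\rho$. Let
$\beta(r)$ be equal to $\min(r,1)r^{-2k-2}$ for $r\geq\varepsilon$, and
constant for $r\leq\varepsilon$. By Lemma~\ref{lem:H1}, we may test
\eqref{eq:moments} against $\beta(\rho)\phi\in H^1_0$. Letting
$\varepsilon\to0$, we obtain by dominated convergence
\begin{multline*}
\db(\chi m_{k+1})+\partial(\chi m_k)\\
=\Big(1_{\rho<1}-(2k+2)\frac\chi\rho\Big)m_{k+1}\db\rho
+\Big(1_{\rho<1}+2k\frac\chi\rho\Big)m_k\partial\rho.
\end{multline*}
The right-hand side is in~$L^2$, and $\chi m_0=\chi\in H^1_{\rm loc}$.
By induction and the ellipticity of~$\db$, every $\chi m_k$ is in
$H^1_{\rm loc}$. Take representatives that are absolutely continuous on
almost all coordinate lines. Expanding the derivatives, we get
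\begin{equation}\label{eq:rec}
\db m_{k+1}+\partial m_k+(k+1)m_{k+1}\db\varphi-k\,m_k\partial\varphi=0
\end{equation}
almost everywhere. Multiply by $\zeta^{k+1}$ and sum over~$k\geq 0$.
Lemma~\ref{lem:interp}, applied to difference quotients, justifies the
termwise differentiation, uniformly on compact subsets of the unit disk.
\end{proof}

\section{Critical values and regularity}

The last term of~\eqref{eq:transport} vanishes at the critical points
of~$f$. We use this to obtain an elliptic system near every nonzero
state, and deduce the continuity and the partial analyticity of~$\rho$.

Let $\cK_n\subseteq\cK$ consist of the measures with exactly $n$ atoms.
It is a real analytic manifold, with the atoms and the weights as
parameters. Every measure of~$\cK$ sufficiently close to a given element
of~$\cK_n$ has at least $n$ atoms.

\begin{lemma}\label{lem:W}
Let $s_0\neq0$ be a state with data $(\varphi_0,\tau_0)$, where
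$\tau_0\in\cK_n$. On a neighborhood of~$s_0$ in~$\cS$, there are a
Lipschitz map $W=W(\varphi,\tau)$ into some~$\C^e$, with $W(s_0)=0$, and
a matrix $A=A(\tau)$ with $\sup\|A\|<1$, such that the following hold.
\begin{enumerate}
\item Almost everywhere on the set where $S$ lies in this neighborhood,
the map $w=W\circ S$ satisfies
\begin{equation}\label{eq:beltrami}
\db w=A\,\partial w.
\end{equation}
\item The restrictions of $W$ and~$A$ to $\R\times\cK_n$ are real
analytic, and that of~$W$ is an immersion at $(\varphi_0,\tau_0)$. In
particular, $s_0$ is an isolated zero of~$W$ among the states with $n$
atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_0$ be the rational function of~$\tau_0$. Put $\zeta_0=0$, and let
$\zeta_1,\dots,\zeta_r$ be the nonzero critical points of~$f_0$ in the
open unit disk. Choose small disjoint disks~$\Delta_i$ centered at these
points, with union~$\Delta$. Near~$\bar\Delta_i$, write
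$f_0=f_0(\zeta_i)+\xi_0^{d_i}$, where $\xi_0$ is a holomorphic
coordinate vanishing at~$\zeta_i$. Let $\cB$ be the Banach space of
bounded holomorphic functions on~$\Delta$ vanishing at~$0$. For
$\xi\in\cB$, define
\[
P_a(\xi)=f_0(\zeta_i)+\xi^{d_i}+\sum_ja_{ij}\,\xi^j\quad\text{on }\Delta_i,
\]
where $1\leq j\leq d_0-1$ if $i=0$, and $0\leq j\leq d_i-2$ if $i\geq1$.
For $\alpha=(i,j)$, let $e_\alpha$ be equal to~$\xi^j$ on~$\Delta_i$ and
to zero elsewhere. The map $(\xi,a)\mapsto P_a(\xi)\in\cB$ is
polynomial, with differential
\begin{equation}\label{eq:diff}
(u,c)\longmapsto Q\,u+\sum_\alpha c_\alpha e_\alpha,
\qquad Q=\frac{dP_a}{d\xi}(\xi).
\end{equation}
At $(\xi_0,0)$, we have $Q=d_i\xi_0^{d_i-1}$, and \eqref{eq:diff} is an
isomorphism by Taylor's formula. By the inverse function theorem, every
$f$ near~$f_0$ in~$\cB$ can be written $f=P_a(\xi)$, where $(\xi,a)$
depends holomorphically on~$f$ and \eqref{eq:diff} is still an
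isomorphism. Set
\[
b=\varphi-\varphi_0+\log\frac{\xi'(0)}{\xi_0'(0)}
\quad\text{and}\quad W=(a,b).
\]
This is a Lipschitz function of the state.

(1) Using~\eqref{eq:diff}, write
$\zeta e_\alpha=Q\,u_\alpha+\sum_\beta B_{\beta\alpha}e_\beta$, with
$u_\alpha\in\cB$. Both $u_\alpha$ and the matrix~$B$ depend
holomorphically on~$f$. Since $f'=Q\,\xi'$,
equation~\eqref{eq:transport} becomes
\[
Q\,Y+\sum_\alpha(\db a+B\,\partial a)_\alpha\,e_\alpha=0,
\]
where
\[
Y=\db\xi+\zeta\,\partial\xi+\zeta\xi'(\db\varphi-\zeta\,\partial\varphi)
+\sum_\alpha u_\alpha\,\partial a_\alpha.
\]
The function~$Y$ is holomorphic on~$\Delta$ and vanishes at~$0$. It is
bounded, because $QY$ is bounded and $Q$ stays away from zero
near~$\partial\Delta$. As \eqref{eq:diff} is injective, $Y=0$ and
$\db a+B\partial a=0$. Computing $Y'(0)$, we arrive at
\[
\db a=-B\,\partial a,\qquad
\db b=-\sum_\alpha\frac{u_\alpha'(0)}{\xi'(0)}\,\partial a_\alpha.
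\]
This has the form~\eqref{eq:beltrami}, where $A$ is block triangular
with diagonal blocks $-B$ and~$0$. At $f=f_0$, the matrix~$B$ represents
the multiplication by~$\zeta$ on $\cB/Q\cB$, so its eigenvalues are
among the~$\zeta_i$. The spectral radius of $A(\tau_0)$ is therefore
less than one. After a complex linear change of coordinates in~$\C^e$,
we have $\|A(\tau_0)\|<1$, and we conclude by continuity.

(2) Analyticity follows from the construction. Consider a tangent vector
to $\R\times\cK_n$ with $\delta W=0$. Since $\delta a=0$, we have
$\delta f=f_0'\,\delta\xi/\xi_0'$ on~$\Delta$. Hence the rational
function
\[
v=\frac{\delta f}{\zeta f_0'}
\]
is holomorphic on~$\Delta$, with $v(0)=\delta\log\xi'(0)$. It is also
holomorphic on the rest of the closed unit disk. Indeed, $\zeta f_0'$
has no zeros there and has double poles at the atoms, where $\delta f$
has poles of order at most two. By~\eqref{eq:circle}, $v$ is purely
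imaginary on the unit circle, so it is a constant $i\theta$. Now
$0=\delta b=\delta\varphi+i\theta$. Thus $\delta\varphi=0$ and
$\delta f=0$, and the tangent vector is zero.
\end{proof}

We will use Wente's inequality~\cite{We,BC}. There is a universal
constant~$C$ such that, on every disk~$D$,
\begin{equation}\label{eq:wente}
\Big|\int_Du\,\Jac(v)\,dA\Big|\leq C\,\|\nabla u\|\,\|\nabla v\|^2
\end{equation}
for all $u\in H^1_0(D)\cap L^\infty(D)$ and $v\in H^1_0(D;\C)$. Here
$\Jac(v)=|\partial v|^2-|\db v|^2$.

The following is the central step of the proof.

\begin{proposition}\label{prop:cont}
The function~$\rho$ has a continuous representative on~$M$, and $\tau_x$
depends continuously on~$x$ where $\rho>0$.
\end{proposition}

\begin{proof}
We show that $S$ has an essential limit at every point~$x_0$ of a chart.
Since $S\in H^1_{\rm loc}$, there are disks~$D_j$ centered at~$x_0$,
with radii $r_j\downarrow0$, such that
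$r_j\int_{\partial D_j}|\nabla S|^2\to0$. The oscillation of~$S$
on~$\partial D_j$ then tends to zero. Passing to a subsequence, the
traces of~$S$ converge uniformly to some $s_*\in\cS$.

Let $R_j\subseteq\cS$ be the essential range of~$S$ on~$D_j$. It is
compact, and it is connected because a nonconstant function in
$H^1(D_j)$ cannot take only two values. So $\cL=\bigcap R_j$ is compact,
connected and nonempty. It is enough to prove that
$\cL\subseteq\{0,s_*\}$, for then $\cL$ is a point.

Suppose not. Among the states of $\cL\setminus\{0,s_*\}$, choose~$s_0$
with the \emph{largest} number~$n$ of atoms, and apply
Lemma~\ref{lem:W}. Let $\cN$ be a closed ball of~$\cS$ around~$s_0$, of
small radius~$2\varepsilon$, which avoids $0$ and~$s_*$. The states
in~$\cN$ have at least $n$ atoms, so those in $\cL\cap\cN$ have exactly
$n$ atoms. By Lemma~\ref{lem:W}(2), $s_0$ is the only zero of~$W$ in
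$\cL\cap\cN$. By compactness, there is $\delta>0$ such that, for all
large~$j$,
\begin{equation}\label{eq:shell}
|W(s)|>2\delta\quad\text{if $s\in R_j$ and }
\varepsilon\leq|s-s_0|\leq2\varepsilon.
\end{equation}
For large~$j$, the trace of~$S$ on~$\partial D_j$ also avoids~$\cN$.

Let $\psi$ be a Lipschitz function on~$\C^e$ vanishing outside the ball
of radius~$2\delta$. Then $\psi(w)$, extended by zero where
$S\notin\cN$, belongs to $H^1_0(D_j)$. Indeed, by~\eqref{eq:shell} it
coincides with $\eta(S)\,\psi(W(S))$, where $\eta$ is a Lipschitz
function supported in~$\cN$ and equal to one on the ball of
radius~$\varepsilon$. Define
\[
E(t)=\int_{D_j\cap\{S\in\cN,\ |w|<t\}}|\nabla w|^2\,dA.
\]
By~\eqref{eq:beltrami}, we have
$|\nabla w|^2\leq C\sum_l\Jac(w_l)$ where $S\in\cN$. Here and below, $C$
does not depend on~$j$.

Let $\delta\leq t<t'\leq2\delta$, with midpoint~$t''$. Let $\psi_1$ and
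$\psi_2$ be the piecewise linear functions decreasing from one to zero
on $[t,t'']$ and on $[t'',t']$, and constant on either side. Put
$u=\psi_1(|w|)$ and $v=\psi_2(|w|)\,w$, extended by zero as above. Since
$\nabla v=\nabla w$ almost everywhere on $\{u\neq0\}$,
inequality~\eqref{eq:wente} yields
\[
E(t)\leq C\sum_l\int_{D_j}u\,\Jac(v_l)\,dA
\leq\frac{C}{(t'-t)^3}\,E(t')^{3/2}.
\]
The numbers $E_k=E(\delta+2^{-k}\delta)$ thus satisfy
$E_{k+1}\leq C\,8^kE_k^{3/2}$. For large~$j$, the first term
$E_0\leq C\int_{D_j}|\nabla S|^2$ is as small as we wish, and induction
gives $E_k\leq64^{-k}E_0$. Hence $E(\delta)=0$. The function
$(\delta-|w|)_+\in H^1_0(D_j)$ then has zero gradient, so it vanishes.
This contradicts $s_0\in R_j$.

Therefore, $S$ has a continuous representative. Near a point where
$S=0$, the function $\rho=\chi$ is continuous. Near a point where
$S\neq0$, the measure~$\tau$ and the function~$e^{i\varphi}$ are
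continuous, and $\varphi\in H^1$. A continuous argument
of~$e^{i\varphi}$ differs from~$\varphi$ by an $H^1$-function with
values in~$2\pi\Z$, that is, by a constant. So $\rho$ is continuous
there as well.
\end{proof}

\begin{proposition}\label{prop:analytic}
The function~$\rho$ is real analytic on a dense open set.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:q}, the open set $\{\rho>0\}$ is dense. On this
set, the number of atoms of~$\tau_x$ is lower semicontinuous and
bounded. It is therefore locally constant on a dense open set~$\Omega$.
Near a point of~$\Omega$, the pair $(\varphi,\tau)$ takes its values in
some $\R\times\cK_n$. By Lemma~\ref{lem:W}(2), the map~$W$ has a real
analytic local left inverse~$G$ on this manifold. Hence
$(\varphi,\tau)=G(w)$, and $w$ is a continuous $H^1$-solution of
\[
\db w=A(G(w))\,\partial w.
\]
This system is elliptic since $\|A\|<1$. Its coefficients are
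continuous, so $w\in W^{1,p}_{\rm loc}$ for all $p<\infty$ by the
Calder\'on--Zygmund estimates, and $w$ is smooth by the Schauder
estimates. Smooth solutions of analytic elliptic systems are real
analytic~\cite{Mo}. Hence so is~$\varphi$.
\end{proof}

\begin{remark}
The atoms of~$\tau_x$ are real analytic on~$\Omega$ too. Locally
on~$\Omega$, almost all the loops of~$\mu$ thus run along at most $2g+1$
pairwise transverse analytic foliations. This is the kind of band
structure that is assumed in~\cite{Ca,Br}.
\end{remark}

\section{Integrability and growth}

We show that the first integral~$f$ is incompatible with smoothness, and
then prove Theorems~\ref{theo:conf} and~\ref{theo:main}.

\begin{proposition}\label{prop:singular}
The function~$\rho$ cannot be both positive and of class~$C^2$.
\end{proposition}

\begin{proof}
Suppose that it is. The metric $\rho^2h$ has unit systole by
Lemmas~\ref{lem:smooth} and~\ref{lem:good}. Let $UM$ be its unit tangent
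bundle, and let $\Lambda\subseteq UM$ be the set of vectors tangent to
systolic loops. This set is closed and invariant under the geodesic
flow. By the argument of Proposition~\ref{prop:finite}, it meets every
fiber in finitely many points, so it has measure zero. It contains the
directions of the atoms of~$\tau_x$ for almost every~$x$, and hence for
every~$x$ by continuity.

By~\eqref{eq:rec} and induction, each $m_k$ is in
$C^{1,\alpha}_{\rm loc}$ for all $\alpha<1$. By
Lemma~\ref{lem:interp}, the local $C^1$-norm of~$m_k$ grows at most
polynomially in~$k$. Expanding in Fourier series, we see that the
integral of a smooth function against~$\tau_x$ is $C^1$ in~$x$, jointly
with any smooth parameters. It follows that $f$ is $C^1$ near each point
$(x,\zeta)$ with $\zeta=e^{2i\theta}$ such that the direction~$\theta$
is not in~$\Lambda$, and that \eqref{eq:transport} holds there.

Along a geodesic with Euclidean unit tangent~$T$, the variable
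$\zeta=T^2$ has derivative
$\zeta(\bar T\,\db\varphi-T\,\partial\varphi)$. So
\eqref{eq:transport}, multiplied by~$\bar T$, says that $f$ is constant
along the geodesics in $UM\setminus\Lambda$. Writing
$\omega_i=e^{2i\theta_i}$, we have $f=-\frac12-\frac i2H$, where
\[
H=\sum_i\lambda_i\cot(\theta_i-\theta).
\]
Thus $\Theta=\arctan H$ is a $C^1$ first integral on
$UM\setminus\Lambda$. Its derivative along the fibers is
\[
p=\frac{\partial\Theta}{\partial\theta}
=\frac{1+\sum\lambda_i\cot^2(\theta_i-\theta)}
{1+\big(\sum\lambda_i\cot(\theta_i-\theta)\big)^2}\geq1.
\]
The function~$p$ is bounded on each fiber. As $\Theta$ increases
by~$\pi$ between consecutive poles of~$H$, the integral of~$p$ over a
fiber is at most $2\pi N$. Hence $p\in L^1(UM)$.

Consider a unit speed geodesic in $UM\setminus\Lambda$, and write $p(t)$
for the value of~$p$ along it. The invariance of~$d\Theta$ means that
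$c(t)J(t)+p(t)\dot J(t)$ is constant for every normal Jacobi field~$J$,
where $c$ is a horizontal derivative of~$\Theta$. Applying this to two
independent Jacobi fields and solving for~$p$, we find that $p$ solves
the Jacobi equation. The solution with $J(0)=0$ and $\dot J(0)=1$ is
then
\[
J(t)=p(0)\,p(t)\int_0^t\frac{dr}{p(r)^2}\leq t\,p(0)\,p(t).
\]
Choose a set $X\subseteq M$ of positive area over which $p\leq C$. Let
$V(x,R)$ be the area of the ball of radius~$R$ around a lift of~$x$ in
the universal cover. It is at most $\int_{U_xM}\int_0^RJ\,dt\,d\theta$.
As the geodesic flow preserves the Liouville measure, we get
\[
\int_XV(x,R)\,dx\leq\frac{CR^2}{2}\int_{UM}p.
\]
But the universal cover is bilipschitz to the hyperbolic plane, so
$V(x,R)$ grows exponentially, uniformly in~$x$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theo:conf}$]
The function~$\rho$ is continuous by Proposition~\ref{prop:cont}. It is
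admissible, as a uniform limit of the~$\rho_\varepsilon$, and the good
loops have $\rho$-length one. So $\rho^2h$ has unit systole, and its
area is~$\sigma(h)$ by Lemma~\ref{lem:smooth}. Uniqueness and the
convergence of minimizing sequences follow from~\eqref{eq:unique}. By
Proposition~\ref{prop:q}, the zeros of~$\rho$ are zeros of~$q$, of which
there are at most $2\kappa(2g-2)\leq4(g-1)(2g+1)$. The last two
assertions are Propositions~\ref{prop:analytic}
and~\ref{prop:singular}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theo:main}$]
Let $u_j^2h_j$ be smooth metrics of unit systole whose areas tend
to~$\sigma_g$, with $h_j$ hyperbolic. The conformal classes of the
genus~$g$ metrics of bounded systolic area lie in a compact subset of
the moduli space; see \cite[\S5]{Gr83} or \cite[\S3]{KS21}. After
applying diffeomorphisms and extracting a subsequence, we may assume
that $h_j$ converges smoothly to a hyperbolic metric~$h$. Then
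$(1+\varepsilon_j)u_j$ is admissible for~$h$, for some
$\varepsilon_j\to0$, and so $\sigma(h)=\sigma_g$. The metric given by
Theorem~\ref{theo:conf} is extremal and has the required properties. A
smooth extremal metric of unit systole would be the minimizer in its own
conformal class, contrary to Theorem~\ref{theo:conf}(3).
\end{proof}

\section{Corollaries and Calabi's surface}

Smooth metrics also fail to be extremal in the local sense.

\begin{corollary}
For every smooth metric on~$M$, there are $C^\infty$-small conformal
deformations which strictly decrease the systolic area.
\end{corollary}

\begin{proof}
Normalize the metric $u^2h$ to unit systole. By
Theorem~\ref{theo:conf}, $u\neq\rho$, so $\|\rho_\varepsilon\|<\|u\|$
for some small~$\varepsilon$. For $0<t\leq1$, the function
$(1-t)u+t\rho_\varepsilon$ is smooth and admissible, and its norm is
less than~$\|u\|$.
\end{proof}

We turn to Theorem~\ref{theo:three}, whose proof is independent of the
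previous sections. It was suggested in \cite[\S4]{KS24} to look in the
conformal class of the $(2,3,12)$ triangle surface of
Schmutz~\cite{Sch}, and our example is built on this surface.

\begin{proof}[Proof of Theorem~$\ref{theo:three}$]
Let $M$ be the cyclic four-fold cover of the boundary of a tetrahedron,
ramified at the four centers of the faces, with monodromy $1\in\Z_4$
around each of them. It has genus three. It is tiled by four dodecagons,
and the $1$-skeleton~$G$ is a trivalent graph with $16$ vertices.

The graph~$G$ has no cycle of length less than six. Indeed, such a cycle
would project to a closed walk without backtracking of length at most
five in the tetrahedron. This walk would be a triangle or a
quadrilateral, with nonzero monodromy $\pm1$ or~$2$.

Make each dodecagon out of twelve Euclidean isosceles triangles with
base~$1$ and apex angle~$\frac\pi4$, as in a regular octagon. The total
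angle is $3\pi$ at the centers and $\frac{9\pi}{4}$ at the vertices, so
$M$ is nonpositively curved. Its area is $12(1+\sqrt2)$. Put
$c=\cos\frac\pi8$, $s=\sin\frac\pi8$ and
\[
L=\frac1s+2c=2c\,(1+\sqrt2)=2(2c+s).
\]
We show that $\sys(M)=L$. Since $L^2=\sqrt2\,(1+\sqrt2)^3$, this gives
$\sigma(M)=18\sqrt2-24$.

\emph{Closed geodesics of length~$L$.}
Let $F$ be a dodecagon with center~$O$, and let $y$ be one of the four
vertices outside~$F$. Its three neighbors lie on~$\partial F$. As $G$
has no short cycles, they are four edges apart along~$\partial F$. Let
$v,v'$ be two of them. Form a loop from the radii $Ov$ and~$Ov'$, each
of length~$\frac1{2s}$, and the diagonal~$vv'$, of length~$2c$, of the
dodecagon with corner $vyv'$. Its angles are $\pi$ and~$2\pi$ at~$O$.
They are $\frac{9\pi}{8}\pm\frac\pi8$ at $v$ and~$v'$. So it is a closed
geodesic of length~$L$. In nonpositive curvature, a closed geodesic is
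noncontractible and is shortest in its free homotopy
class~\cite[Ch.~II.4, II.6]{BH}.

\emph{Chords.}
Let two points of~$\partial F$ be at distance $t\leq6$
along~$\partial F$, and at distance~$\ell$ in~$F$. We claim that
\begin{equation}\label{eq:chord}
\ell\geq\frac L6\,\min(t,3).
\end{equation}
If $t\geq4$, the shortest path goes through~$O$, and
$\ell\geq1+\sqrt2>\frac L2$. If $t<4$, it is a chord of a regular
octagon, and the boundary arc runs along $k\leq5$ sides. Projecting onto
the direction which bisects the first and last of these sides, we get
\[
\ell\geq
\begin{cases}
c\,t & \text{if } k\leq2,\\
1+(t-1)/\sqrt2 & \text{if } k=3, \text{ where } 1\leq t\leq3,\\
2c+(t-2)s & \text{if } k=4, \text{ where } 2\leq t\leq4,\\
1+\sqrt2 & \text{if } k=5.
\end{cases}
\]
Each case implies~\eqref{eq:chord}, since $\frac L2=2c+s$ and
$\frac L6<\frac34$.

\emph{The systole.}
Cut a systolic loop into arcs, each lying in a dodecagon with endpoints
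on its boundary. Replace each arc with a shortest boundary arc, of
length~$t_i$. The resulting loop in~$G$ is noncontractible, so
$\sum t_i\geq6$. If $\sum\min(t_i,3)\geq6$, we conclude
by~\eqref{eq:chord}. Otherwise, one arc, lying in a dodecagon~$F$, has
$t_i>3$, and the others form a path of length less than~$3$ in~$G$.
After removing backtracking, this path cannot lie in~$\partial F$,
because $t_i>3$. It therefore leaves~$\partial F$ exactly once, along
two edges $vyv'$ as above. The systolic loop is then homotopic to one of
our closed geodesics of length~$L$. Hence $\sys(M)=L$.
\end{proof}

\begin{remark}
We do not claim that this surface is extremal. Concerning
Theorem~\ref{theo:main}, we have not proved that the complement
of~$\Omega$ is a finite union of curves, as Calabi's picture predicts,
nor that the zeros of~$\rho$ are conical singularities. The
nonorientable case is not covered either: one-sided systolic loops may
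pass through a point in infinitely many directions, and
Proposition~\ref{prop:finite} is then unavailable.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADS} Ambrosio, L.; Di Marino, S.; Savar\'e, G.\, On the duality
between $p$-modulus and probability measures. \emph{J. Eur. Math. Soc.}
17 (2015), 1817--1853.

\bibitem{Bav} Bavard, C.\, L'aire systolique conforme des groupes
cristallographiques du plan. \emph{Ann. Inst. Fourier} 43 (1993),
815--842.

\bibitem{BM} Bialy, M.; Mironov, A.\, Rich quasi-linear system for
integrable geodesic flows on $2$-torus. \emph{Discrete Contin. Dyn.
Syst.} 29 (2011), 81--90.

\bibitem{BC} Brezis, H.; Coron, J.-M.\, Multiple solutions of
$H$-systems and Rellich's conjecture. \emph{Comm. Pure Appl. Math.} 37
(1984), 149--187.

\bibitem{BH} Bridson, M.; Haefliger, A.\, Metric spaces of non-positive
curvature. Springer, 1999.

\bibitem{Br} Bryant, R.\, On extremals with prescribed Lagrangian
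densities. \emph{Manifolds and geometry (Pisa, 1993)}, Cambridge Univ.
Press, 1996. arXiv:dg-ga/9406001.

\bibitem{Ca} Calabi, E.\, Extremal isosystolic metrics for compact
surfaces. \emph{S\'emin. Congr.} 1 (1996), Soc. Math. France, 167--204.

\bibitem{CJS} Carlier, G.; Jimenez, C.; Santambrogio, F.\, Optimal
transportation with traffic congestion and Wardrop equilibria.
\emph{SIAM J. Control Optim.} 47 (2008), 1330--1350.

\bibitem{CV} Chodosh, O.; Vikman, N.\, Macroscopic scalar curvature
bounds on surfaces. arXiv:2609.00186.

\bibitem{Gr83} Gromov, M.\, Filling Riemannian manifolds.
\emph{J. Differential Geom.} 18 (1983), 1--147.

\bibitem{GK} Guillemin, V.; Kazhdan, D.\, Some inverse spectral results
for negatively curved $2$-manifolds. \emph{Topology} 19 (1980),
301--312.

\bibitem{HZ} Headrick, M.; Zwiebach, B.\, Minimal-area metrics on the
Swiss cross and punctured torus. \emph{Comm. Math. Phys.} 377 (2020).
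arXiv:1806.00450.

\bibitem{KS21} Katz, M.; Sabourau, S.\, Systolically extremal
nonpositively curved surfaces are flat with finitely many singularities.
\emph{J. Topol. Anal.} 13 (2021), 319--347.

\bibitem{KS24} Katz, M.; Sabourau, S.\, Nonpositively curved surfaces
are Loewner. arXiv:2404.00757.

\bibitem{Ko} Kolokol'tsov, V.\, Geodesic flows on two-dimensional
manifolds with an additional first integral that is polynomial in the
velocities. \emph{Math. USSR-Izv.} 21 (1983), 291--306.

\bibitem{Li} Li, Q.\, Every closed oriented surface of positive genus is
Loewner. arXiv:2609.04284.

\bibitem{Mo} Morrey, C.\, On the analyticity of the solutions of
analytic non-linear elliptic systems of partial differential
equations~I. \emph{Amer. J. Math.} 80 (1958), 198--218.

\bibitem{Pa} Paternain, G.\, Geodesic flows. Birkh\"auser, 1999.

\bibitem{PU} Pestov, L.; Uhlmann, G.\, Two dimensional compact simple
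Riemannian manifolds are boundary distance rigid. \emph{Ann. of Math.}
161 (2005), 1093--1110.

\bibitem{Sab} Sabourau, S.\, Isosystolic genus three surfaces critical
for slow metric variations. \emph{Geom. Topol.} 15 (2011), 1477--1508.

\bibitem{San} Santambrogio, F.\, Regularity via duality in calculus of
variations and degenerate elliptic PDEs. \emph{J. Math. Anal. Appl.} 457
(2018), 1649--1674.

\bibitem{Sch} Schmutz, P.\, Riemann surfaces with shortest geodesic of
maximal length. \emph{Geom. Funct. Anal.} 3 (1993), 564--631.

\bibitem{We} Wente, H.\, An existence theorem for surfaces of constant
mean curvature. \emph{J. Math. Anal. Appl.} 26 (1969), 318--344.

\bibitem{WZ} Wolf, M.; Zwiebach, B.\, The plumbing of minimal area
surfaces. \emph{J. Geom. Phys.} 15 (1994), 23--56.

\bibitem{Zw} Zwiebach, B.\, How covariant closed string theory solves a
minimal area problem. \emph{Comm. Math. Phys.} 136 (1991), 83--118.

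\end{thebibliography}
\end{document}
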